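\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\Pic{\operatorname{Pic}}
\def\Spec{\operatorname{Spec}}
\def\Proj{\operatorname{Proj}}
\def\cone{\operatorname{cone}}
\def\ct{\operatorname{ct}}
\def\div{\operatorname{div}}
\def\vol{\operatorname{vol}}

\begin{document}

\title[On mirrors of Fano manifolds with torus action]
{On mirrors of Fano manifolds with a torus action of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

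\begin{abstract}
Mirror symmetry predicts that the quantum period of a Fano manifold is the period of a Laurent polynomial whose Newton polytope describes a toric degeneration of the manifold. We prove this in every dimension for Fano manifolds with a torus action of complexity one, apart from an explicit class of conic fibrations. For fourfolds we prove it without exception. In every dimension at least nine, the exceptional class contains manifolds with no toric degeneration. The main tool is a lattice point argument in the anticanonical complex, which restricts the exponents in the relations of the Cox ring.
\end{abstract}

\maketitle

\section{The main results}
\label{sec:main}

Our subject is mirror symmetry for Fano manifolds, by which we mean smooth complex projective varieties $X$ with $-K_X$ ample. The \emph{quantum period} of $X$ is the following series of Gromov--Witten invariants:
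$$
G_X(t) \ := \ 1 + \sum_{d \ge 2} \ \sum_{-K_X \cdot \beta = d}
\langle [\mathrm{pt}]\,\psi^{d-2} \rangle_{0,1,\beta} \; t^d .
$$
A \emph{toric degeneration} of $X$ is a flat projective family $\mathcal{X} \to C$ over a smooth connected curve, with $-K_{\mathcal{X}}$ being $\QQ$-Cartier and relatively ample, such that one fiber $X_0$ is a normal toric variety, all other fibers are smooth and $X$ is among the fibers. We write $\ct(f)$ for the constant term of a Laurent polynomial $f$.

\begin{definition}
\label{def:mirror}
A \emph{toric mirror} of a Fano manifold $X$ is a Laurent polynomial $f$ in $\dim(X)$ variables with the following properties.
\begin{enumerate}
\item
We have $G_X(t) = \sum_{d \ge 0} \ct(f^d)\,t^d/d!$.
\item
The Newton polytope of $f$ has primitive vertices and contains the origin in its interior, and the fan over its faces defines the special fiber of a toric degeneration of $X$.
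\end{enumerate}
\end{definition}

Przyjalkowski~\cite{Pr} conjectures that every Fano manifold has a toric mirror; he asks in addition for a Calabi--Yau compactification of $f$, which we do not treat. The same expectation underlies the classification program of Coates, Corti, Galkin, Golyshev and Kasprzyk~\cite{CCGGK}. Mirrors are known for toric Fano manifolds~\cite{Gi}, for threefolds~\cite{ILP,CCGK,Pr} and for toric complete intersections with suitable nef partitions~\cite{CKP,DH}. Johnston~\cite{Jo} obtains Laurent mirrors under a hypothesis on an anticanonical divisor.

We consider all Fano manifolds with a torus action of \emph{complexity one}, that is, an effective action of a torus of dimension $\dim(X)-1$. By~\cite{HaSu,HaHe}, the Cox ring of such a manifold has generators $T_\varrho$, $\varrho \in I$, and $r-1$ relations of a common degree $\mu \in \Pic(X)$. These are trinomials formed from $r+1$ monomials $T^{l_0}, \ldots, T^{l_r}$ in disjoint sets of variables. We call $X$ a \emph{diagonal conic fibration} if it is a hypersurface
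$$
ax^2 + by^2 + cz^2 \ = \ 0
$$
in a toric $\PP_2$-bundle over a smooth complete toric variety $B$, where $x,y,z$ are the fiber coordinates and $a,b,c$ are pairwise coprime squarefree monomials in the Cox coordinates of $B$, possibly equal to one.

\begin{theorem}
\label{thm:mirror}
For Fano manifolds $X$ of dimension $n$ with a torus action of complexity one, the following holds.
\begin{enumerate}
\item
If $X$ is not a diagonal conic fibration, then it has a toric mirror.
\item
If $n \le 4$, then $X$ has a toric mirror.
\item
For every $n \ge 9$, there is an $X$ such that no Fano manifold deformation equivalent to $X$ admits a toric degeneration.
\end{enumerate}
\end{theorem}

The mirrors are explicit and have nonnegative integral coefficients; see Construction~\ref{constr:f}. For diagonal conic fibrations of arbitrary dimension, we give a sufficient condition in Lemma~\ref{lem:half} and an obstruction in Proposition~\ref{prop:obstr}. We do not decide whether~(ii) extends to $5 \le n \le 8$.

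The proof has two ingredients. The first is a formula for the quantum period, valid without exception. Givental's theorem~\cite{Gi} requires $\mu$ to be nef, which fails in general; we use quasimap wall-crossing~\cite{CK,Zh} instead. For a curve class $\beta$, put $\beta_\varrho := \deg(T_\varrho) \cdot \beta$.

\begin{theorem}
\label{thm:period}
Let $X$ be a Fano manifold with a torus action of complexity one. Then
$$
G_X(t) \ = \ e^{-\kappa t} \sum_{\beta}
\frac{(\mu \cdot \beta)!^{\,r-1}}{\prod_{\varrho \in I} \beta_\varrho!}\; t^{-K_X \cdot \beta},
$$
where $\beta$ runs through the integral classes with $\beta_\varrho \ge 0$ for all $\varrho \in I$, and $\kappa$ is the coefficient of $t$ in the sum.
\end{theorem}

As soon as $r-1$ of the monomials $T^{l_i}$ are squarefree, this formula leads to a toric mirror. The second ingredient says that the remaining case is very special.

\begin{theorem}
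\label{thm:structure}
Let $X$ be a Fano manifold with a torus action of complexity one. If at least three of the monomials $T^{l_i}$ are not squarefree, then $X$ is a diagonal conic fibration and $ax^2+by^2+cz^2$ is the only defining relation of its Cox ring.
\end{theorem}

For threefolds, compare the list of S\"u\ss~\cite{Su}. Our proof works in the lineality part of the anticanonical complex of Bechtold, Hausen, Huggenberger and Nicolussi~\cite{BHHN}. They show that the exponents at a log terminal point form a platonic triple; see also~\cite{ABHW}. For a Fano manifold, we obtain a strict version of their inequality, and integrality then leaves only the triple $(2,2,2)$.

\begin{example}
Grade the variables $e_1,e_2,e_3,a_1,a_2,b_1,b_2,x,y,z$ by the columns of
$$
\left[
\begin{array}{rrrrrrrrrr}
1&1&1&0&-2&0&0&1&0&0\\
0&0&0&1&1&0&0&-1&0&0\\
0&0&0&0&0&1&1&0&-1&0\\
0&0&0&0&0&0&0&1&1&1
\end{array}
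\right].
$$
The relation $a_1a_2x^2+b_1b_2y^2+z^2$ defines a smooth Fano fivefold in a $\PP_2$-bundle over $\PP(\mathcal{O}_{\PP_2} \oplus \mathcal{O}_{\PP_2}(2)) \times \PP_1$. The class $\mu$ has degree $-2$ on the lines of the plane $a_2=b_1=y=z=0$ and so is not nef. Construction~\ref{constr:f}, applied to the monomials $b_1yz$ and $a_1a_2x^2$, gives the toric mirror
$$
u_1+u_2+\frac{s^2w}{u_1u_2}+v+\Bigl(s+\frac{1}{sw}\Bigr)p+\frac{p^2}{w}-2,
\qquad
p \ := \ 1+w+\frac{1}{v}.
$$
\end{example}

\tableofcontents

\section{Quantum periods}
\label{sec:periods}

In this section we fix the notation and prove Theorem~\ref{thm:period}. The following description is taken from~\cite{HaSu,HaHe}; see also~\cite[Sec.~3.4]{ADHL} and~\cite[Sec.~3]{BHHN}.

\begin{setting}
\label{set:cox}
Let $X$ be a Fano manifold of dimension $n$ with a torus action of complexity one. There are $r \ge 1$, a partition $I = I_0 \sqcup \ldots \sqcup I_r \sqcup I_\infty$ with $I_0, \ldots, I_r$ nonempty, and pairwise distinct primitive vectors
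$$
v_\varrho = (l_\varrho \varepsilon_i, d_\varrho) \ \text{ for } \varrho \in I_i,
\qquad\quad
v_\varrho = (0,d_\varrho) \ \text{ for } \varrho \in I_\infty
$$
in $\ZZ^r \times \ZZ^{n-1}$. Here $l_\varrho \ge 1$, the $\varepsilon_1, \ldots, \varepsilon_r$ form the standard basis of $\ZZ^r$ and $\varepsilon_0$ is minus their sum. If $P$ is the matrix with columns $v_\varrho$, then
$$
\Pic(X) \ = \ \ZZ^I/\mathrm{im}(P^*),
\qquad\quad
\mathcal{R}(X) \ = \ \CC[T_\varrho; \, \varrho \in I]/\langle g_1, \ldots, g_{r-1} \rangle .
$$
The $g_j$ are linear combinations of the monomials $T^{l_i} := \prod_{\varrho \in I_i} T_\varrho^{l_\varrho}$ and form a regular sequence. The toric case is $r=1$. For $r \ge 2$ we assume, as we may, that no $T^{l_i}$ is a single variable.

Let $w_\varrho$ be the degree of $T_\varrho$ and $\mu$ the common degree of the $T^{l_i}$. Then
$$
-K_X \ = \ \sum_{\varrho \in I} w_\varrho \, - \, (r-1)\mu .
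$$
Since $\Pic(X)$ is torsion free, $P$ is surjective. The lattice of curve classes, dual to $\Pic(X)$, is $\ker(P) \subseteq \ZZ^I$, with $w_\varrho \cdot \beta = \beta_\varrho$. The torus $H$ with character group $\Pic(X)$ acts on $W := \Spec \mathcal{R}(X)$. The set $W^{ss}$ of semistable points for $-K_X$ is smooth, $H$ acts freely on it, and the quotient is $X$.
\end{setting}

We recall what we need from quasimap theory~\cite{CKM,CK}. It applies to a projective quotient $X = W^{ss}/H$, where $W$ is an affine local complete intersection, and $W^{ss} = W^s$ is smooth with free $H$-action. A nonzero class $\beta$ of a quasimap has positive degree with respect to the polarization, which for us is $-K_X$. The group $\CC^*$, with equivariant parameter $\hbar$, acts on the space of quasimaps of class $\beta$ from a parametrized $\PP_1$. This space has virtual dimension $n - K_X \cdot \beta$. Let $F_\beta$ be the fixed locus where the whole class is concentrated in a base point at $0 \in \PP_1$, and let $\mathrm{ev} \colon F_\beta \to X$ be evaluation at the generic point. One sets
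$$
\mathbb{I} \ := \ 1 + \sum_{\beta \ne 0} q^\beta\, \mathbb{I}_\beta,
\qquad\quad
\mathbb{I}_\beta \ := \ \mathrm{ev}_* \frac{[F_\beta]^{\rm vir}}{e_{\CC^*}(N^{\rm vir})}.
$$
Zhou's wall-crossing theorem in genus zero~\cite{Zh} states that $\mathbb{I}$ is Givental's $J$-function of $X$, evaluated at the insertion given by the part of $\hbar\,\mathbb{I}-\hbar$ with nonnegative powers of $\hbar$. No convexity is required. For complete formulas for such $I$-functions, see~\cite{Wa,We}; we only need the component in $H^0(X)$.

\begin{proof}[Proof of Theorem~\ref{thm:period}]
Let $\zeta$ be the coordinate at $0 \in \PP_1$. A point of $F_\beta$ is given by sections $c_\varrho \zeta^{\beta_\varrho}$ of $\mathcal{O}(\beta_\varrho)$, where $c_\varrho = 0$ if $\beta_\varrho < 0$ and $(c_\varrho) \in W^{ss}$. Its image under $\mathrm{ev}$ is the class of $(c_\varrho)$.

If $\beta_\varrho < 0$ for some $\varrho$, then $\mathrm{ev}$ maps $F_\beta$ into the divisor $T_\varrho = 0$. So $\mathbb{I}_\beta$ has no component in $H^0(X)$. If all $\beta_\varrho$ are nonnegative, then so is $\mu \cdot \beta$, and $F_\beta = X$. The virtual tangent space consists of the sections of $\bigoplus \mathcal{O}(\beta_\varrho)$, minus those of $\mathcal{O}(\mu\cdot\beta)^{r-1}$, minus the Lie algebra of $H$. Its fixed part is the tangent bundle of $X$, and its moving part gives
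$$
\mathbb{I}_\beta \ = \
\frac{\prod_{k=1}^{\mu \cdot \beta} (\mu + k\hbar)^{r-1}}
{\prod_{\varrho \in I} \prod_{k=1}^{\beta_\varrho} (w_\varrho + k\hbar)} .
$$
Hence, for $\hbar = 1$ and $q^\beta = t^{-K_X \cdot \beta}$, the $H^0$-component of $\mathbb{I}$ is the sum in the assertion.

By the virtual dimension, the $H^{2k}$-component of any $\mathbb{I}_\beta$ carries the power $\hbar^{K_X \cdot \beta - k}$. Thus only $k=0$ and $-K_X \cdot \beta = 1$ contribute to the nonnegative part of $\hbar\,\mathbb{I}-\hbar$, which therefore equals $\kappa t \cdot 1$. By the wall-crossing theorem and the string equation, $\mathbb{I}$ is $e^{\kappa t/\hbar}$ times the $J$-function at the origin. The $H^0$-component of the latter at $\hbar=1$ is $G_X(t)$.
\end{proof}

\section{Laurent polynomials and degenerations}
\label{sec:laurent}

We now produce toric mirrors from suitable monomials of degree $\mu$. The construction is Przyjalkowski's method~\cite{Pr,CKP}, combined with the binomial degenerations of Doran and Harder~\cite{DH}. We include the proof, as we have no nef partition at our disposal.

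\begin{construction}
\label{constr:f}
In Setting~\ref{set:cox}, a \emph{binomial system} consists of a partition $I = S_0 \sqcup \ldots \sqcup S_{r-1}$ and a vector $k \in \ZZ_{\ge 0}^{S_0}$ such that the monomials
$$
T^k \ := \ \prod_{\varrho \in S_0} T_\varrho^{k_\varrho},
\qquad\quad
T^{S_i} \ := \ \prod_{\varrho \in S_i} T_\varrho, \quad 1 \le i \le r-1,
$$
all have degree $\mu$. The exponent vectors $m_i$ of $T^{S_i}/T^k$ lie in $\mathrm{im}(P^*)$ and hence are linear forms on $\ZZ^{r+n-1}$. Their common kernel $N$ has rank $n$. As $\ZZ^I/\langle m_1, \ldots, m_{r-1} \rangle$ is torsion free, the dual of $N$ is $M := \mathrm{im}(P^*)/\langle m_1, \ldots, m_{r-1} \rangle$. We put
$$
f \ := \ \sum_{\varrho \in S_0} \chi^{v_\varrho}
\prod_{i=1}^{r-1} \Bigl( \sum_{\varrho' \in S_i} \chi^{v_{\varrho'}} \Bigr)^{k_\varrho} .
$$
Every $m_i$ vanishes on the exponents of $f$, so $f \in \ZZ[N]$ is a Laurent polynomial in $n$ variables.
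\end{construction}

\begin{proposition}
\label{prop:mirror}
For every binomial system, $f - \ct(f)$ is a toric mirror of $X$.
\end{proposition}

The following lemma identifies the special fiber. Let $Q \subseteq N_\QQ$ be the Newton polytope of $f$ and let $Q^\vee \subseteq M_\QQ$ be the set of linear forms that are at least $-1$ on $Q$.

\begin{lemma}
\label{lem:binomial}
The binomials $T^{S_i}-T^k$ form a regular sequence. If $R^0$ is the corresponding factor ring, then $\bigoplus_{j \ge 0} R^0_{-jK_X}$ is the graded semigroup algebra whose $j$-th piece has the basis $jQ^\vee \cap M$.
\end{lemma}

\begin{proof}
For a suitable lexicographic order, the leading terms of the binomials are the pairwise coprime monomials $T^{S_i}$. So we have a regular sequence and a Gr\"obner basis. The standard monomials are the $T^s$ with $\min_{S_i}(s) = 0$ for $1 \le i \le r-1$. Any $s \in \ZZ^I$ is congruent modulo the $m_i$ to exactly one vector with these minima equal to zero, and that vector is nonnegative if and only if
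$$
s_\varrho + k_\varrho \sum_{i=1}^{r-1} \min_{\varrho' \in S_i} s_{\varrho'} \ \ge \ 0
\qquad \text{for all } \varrho \in S_0 .
$$
Thus $R^0$ is the algebra of the semigroup of classes satisfying these inequalities. Since $-K_X = \sum_{S_0} w_\varrho$, the classes of degree $-jK_X$ are represented by $j \mathbf{1}_{S_0} + u$ with $u \in M$. For them, the inequalities say that $u$ is at least $-j$ on $Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mirror}]
By the multinomial theorem,
$$
\frac{f^d}{d!} \ = \ \sum_{\beta} \frac{m!^{\,r-1}}{\prod_{\varrho \in I} \beta_\varrho!}\, \chi^{P(\beta)},
\qquad
m \ := \ \sum_{\varrho \in S_0} k_\varrho \beta_\varrho,
$$
where $\beta \in \ZZ_{\ge 0}^I$ has sum $d$ over $S_0$ and sum $m$ over each other $S_i$. For $\beta \in \ker(P)$, the first condition reads $-K_X \cdot \beta = d$ and the others hold automatically, with $m = \mu \cdot \beta$. Now Theorem~\ref{thm:period} gives $\kappa = \ct(f)$ and Property~\ref{def:mirror}~(i).

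Consider the rings $R^\tau$ defined by the relations $(1-\tau)(T^{S_i}-T^k) + \tau g_i$. These form a regular sequence for all $\tau$ in an open set $C \subseteq \CC$ containing $0$ and $1$. By the Koszul complex, the multigraded Hilbert function of $R^\tau$ is constant on $C$. Hence the schemes $\Proj \bigoplus_j R^\tau_{-jK_X}$ form a flat projective family $\mathcal{X} \to C$. The fiber over $1$ is $X$. After shrinking $C$, all fibers over $C \setminus \{0\}$ are Fano manifolds.

Lemma~\ref{lem:binomial} gives $\vert jQ^\vee \cap M \vert = h^0(X,-jK_X)$. In particular $Q^\vee$ is bounded, so the origin is an interior point of $Q$ and $f - \ct(f)$ has Newton polytope $Q$ as well. The fiber $X_0$ is the toric variety of the fan over the faces of $Q$. Let $k_F$ be the divisibility of the vertex of $Q$ dual to the facet $F$ of $Q^\vee$. With volumes normalized by the lattice and braces denoting fractional parts, the Ehrhart quasipolynomial begins with
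$$
\vert jQ^\vee \cap M \vert \ = \
\vol(Q^\vee)\, j^n + j^{n-1} \sum_F \vol(F)\Bigl(\frac12 - \Bigl\{\frac{j}{k_F}\Bigr\}\Bigr) + O(j^{n-2}).
$$
By Kodaira vanishing on $X$, the left hand side is a polynomial in $j$. Comparing $j \equiv 0$ with $j \equiv 1$ modulo all the $k_F$, we obtain $k_F = 1$. So the vertices of $Q$ are primitive.

Finally, $\mathcal{X}$ is normal because its fibers are. For sufficiently divisible $j$, the sheaf $\mathcal{O}_{\mathcal{X}}(j)$ is invertible and relatively ample. It agrees with $-jK_{\mathcal{X}}$ on $X$, and hence on all fibers over $C \setminus \{0\}$. As all fibers are integral, the two differ by a divisor pulled back from $C$. Thus $\mathcal{X} \to C$ is a toric degeneration of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}~(i)]
By Theorem~\ref{thm:structure}, proved in the next section, we may assume that $T^{l_2}, \ldots, T^{l_r}$ are squarefree. Then $S_i := I_{i+1}$ for $1 \le i \le r-1$ and $T^k := T^{l_1}$ define a binomial system, and Proposition~\ref{prop:mirror} applies.
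\end{proof}

\begin{remark}
In this case, rescaling the variables brings the relations into the form $T^{l_i} - T^{l_1} + \lambda_i T^{l_0}$, where $2 \le i \le r$. Then $R^\tau \cong \mathcal{R}(X)$ for all $\tau \ne 0$, and the family is an equivariant test configuration of the kind studied by Ilten and S\"u\ss~\cite{IS}.
\end{remark}

\section{Structure of the relations}
\label{sec:structure}

This section contains the proof of Theorem~\ref{thm:structure}. We keep Setting~\ref{set:cox}, with $r \ge 2$. Let $\Sigma$ be the fan of the minimal toric ambient variety of $X$. Its rays are generated by the $v_\varrho$, and we identify a cone with the set $J \subseteq I$ of its rays. We use the following facts; see~\cite[Sec.~3.3]{ADHL}, \cite[Sec.~3]{BHHN} and~\cite{Te}.
\begin{itemize}
\item
Since $X$ is smooth, all cones of $\Sigma$ are regular.
\item
Since $-K_X$ is ample, it is a combination with positive coefficients of the $w_\varrho$, $\varrho \notin J$, for every cone $J$.
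\item
Since $X$ is complete, the support of $\Sigma$ contains the tropical variety of $X$. This is the union of the half spaces $\cone(\varepsilon_i) \times \QQ^{n-1}$, which meet in $\lambda := 0 \times \QQ^{n-1}$.
\end{itemize}
As in~\cite{BHHN}, a cone is called \emph{big} if it meets each of $I_0, \ldots, I_r$. We first determine the exponents.

\begin{proposition}
\label{prop:222}
Assume that at least three of the $T^{l_i}$ are not squarefree. Then $r=2$ and the monomials are $ax^2$, $by^2$, $cz^2$, where $x,y,z$ are variables and $a,b,c$ are squarefree monomials in the other variables. Moreover, $v_x+v_y+v_z=0$.
\end{proposition}

We need two lemmas. The first collects consequences of smoothness and ampleness. A lattice point $v \in \lambda$ has a unique expression $v = \sum c_\varrho v_\varrho$ with integers $c_\varrho \ge 0$ supported on a cone of $\Sigma$. The number $m(v) := \sum_{I_i} l_\varrho c_\varrho$ does not depend on $i$, and we set
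$$
\varphi(v) \ := \ \sum_{\varrho \in I} c_\varrho - (r-1)m(v).
$$
The inequality $\varphi \le 1$ describes the lineality part of the anticanonical complex.

\begin{lemma}
\label{lem:positive}
The following statements hold.
\begin{enumerate}
\item
If $J$ is a big cone, then for at least $r-1$ indices $i$ the set $J \cap I_i$ consists of a single $\varrho$, and this satisfies $l_\varrho = 1$.
\item
For every lattice point $0 \ne v \in \lambda$ we have $\varphi(v) \ge 1$. Equality implies $v = v_\varrho$ with $\varrho \in I_\infty$.
\item
If $0 \ne \beta \in \ker(P)$ is nonnegative outside a cone $J$, then $-K_X \cdot \beta > 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In~(i), a point whose vanishing coordinates are exactly those in $J$ lies in $W^{ss}$. The Jacobian of the $g_j$ has rank $r-1$ there. So at least $r-1$ of the monomials $T^{l_i}$ have nonzero gradient, which is the claim.

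In~(ii), the case $m(v)=0$ is clear. If $m(v) > 0$, then the $c_\varrho$ are supported on a big cone. By~(i), there are $r-1$ indices $i$ with $\sum_{I_i} c_\varrho = m(v)$. The other two give $\varphi(v) \ge 2$.

In~(iii), the class $\beta$ is not supported on $J$, as the rays of $J$ are linearly independent. Pair $\beta$ with a positive expression of $-K_X$ in the $w_\varrho$, $\varrho \notin J$.
\end{proof}

A cone of $\Sigma$ is a \emph{cell} if its relative interior meets $\lambda$ in a set of dimension $n-1$. The cells cover $\lambda$. A cell is either big and of full dimension $r+n-1$, or it consists of $n-1$ elements of $I_\infty$.

\begin{lemma}
\label{lem:cell}
For every cell $J$, there are integers $n_\varrho \ge 0$ and $e \ge 0$ with
$$
-K_X \ = \ \sum_{\varrho \notin J} n_\varrho w_\varrho + e\mu .
$$
If $J$ is big, we can achieve $e=0$ and $n_\varrho \ge 1$ for all $\varrho \notin J$. Otherwise, we can achieve $e \ge 1$.
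\end{lemma}

\begin{proof}
If $J$ is big, then its rays form a lattice basis. So the $w_\varrho$, $\varrho \notin J$, form a basis of $\Pic(X)$, and ampleness gives the claim.

Let $J \subseteq I_\infty$. Move a relative interior point of $J$ slightly in the direction $(\varepsilon_i,0)$. It enters the relative interior of a cone containing $J$. This cone is not big, since otherwise its rays would be linearly dependent. Thus it equals $J \cup \{\varrho_i\}$ with $\varrho_i \in I_i$, and regularity forces $l_{\varrho_i}=1$. Consequently, $\mu$ and the $w_\varrho$ with $\varrho \notin J \cup \{\varrho_0, \ldots, \varrho_r\}$ form a basis of $\Pic(X)$.

Look at the dual basis of $\ker(P)$. The element dual to $\mu$ has entry $1$ at each $\varrho_i$ and is nonnegative outside $J$. The element dual to $w_\varrho$ is nonnegative outside $J \cup \{\varrho_i\}$ if $\varrho \in I_i$, and outside $J$ if $\varrho \in I_\infty$. By Lemma~\ref{lem:positive}~(iii), all coordinates of $-K_X$ in our basis are positive.
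\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:222}]
Choose any $\varrho_i \in I_i$, $0 \le i \le r$, such that at least three of the $l_{\varrho_i}$ exceed one. Let $L$ be the least common multiple of the $l_{\varrho_i}$ and put
$$
v \ := \ \sum_{i=0}^r \frac{L}{l_{\varrho_i}}\, v_{\varrho_i} \ \in \ \lambda,
\qquad\quad
\ell \ := \ L\Bigl(2 - \sum_{i=0}^r \Bigl(1 - \frac{1}{l_{\varrho_i}}\Bigr)\Bigr).
$$
Subtracting the expression $v = \sum c_\varrho v_\varrho$ from the defining one yields a class $\beta \in \ker(P)$. By Lemma~\ref{lem:positive}~(i), the $\varrho_i$ do not form a cone, so $\beta \ne 0$. Parts~(ii) and~(iii) give
\begin{equation}
\label{eq:strict}
-K_X \cdot \beta \ = \ \ell - \varphi(v) \ > \ 0,
\qquad\quad
\varphi(v) \ \ge \ 0.
\end{equation}
In particular, $\ell > 0$. So exactly three of the $l_{\varrho_i}$ exceed one, and they form one of the triples
$$
(2,2,l), \qquad (2,3,3), \qquad (2,3,4), \qquad (2,3,5).
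$$
We have $\ell = 2$ for $(2,2,l)$ with $l$ odd, and $\ell = 1$ in all other cases.

We claim that $v=0$. Otherwise, \eqref{eq:strict} and Lemma~\ref{lem:positive}~(ii) show that the triple is $(2,2,l)$ with odd $l \ge 3$, that $v = v_\varrho$ with $\varrho \in I_\infty$, and that $-K_X \cdot \beta = 1$. Apart from the entry $-1$ at $\varrho$, the nonzero entries of $\beta$ are among $2$, $l$, $2l$, and we have $\mu \cdot \beta = 2l$. Apply Lemma~\ref{lem:cell} to a cell containing $\varrho$. It exhibits $1$ as a nonnegative integral combination of $2$ and $l$, which is absurd.

Thus $\sum d_{\varrho_i}/l_{\varrho_i} = 0$. Since $v_{\varrho_i}$ is primitive, the $i$-th summand has order $l_{\varrho_i}$ in $(\QQ/\ZZ)^{n-1}$. So each entry of the triple divides the least common multiple of the other two. This leaves only $(2,2,2)$.

All this holds for every choice of the $\varrho_i$ as above. The $v_\varrho$ are primitive and pairwise distinct, so changing a single $\varrho_i$ would destroy the equation $v=0$. Hence each of the three monomials in question has exactly one exponent greater than one, and any further monomial is a single variable. The latter was excluded in Setting~\ref{set:cox}, and so $r=2$.
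\end{proof}

In the situation of Proposition~\ref{prop:222}, we say that a variable has \emph{color} $a$, $b$ or $c$ if it divides the respective monomial. The next statement completes the proof of Theorem~\ref{thm:structure}.

\begin{proposition}
\label{prop:bundle}
In the situation of Proposition~\ref{prop:222}, the manifold $X$ is a diagonal conic fibration over a toric variety $B$ whose Cox coordinates are the variables other than $x,y,z$. Every maximal cone $J'$ of the fan of $B$ contains at least two colors and at most one ray of each color. If $J'$ contains the color $a$, then $J' \cup \{y,z\} \in \Sigma$, and likewise for $b$ and $c$.
\end{proposition}

\begin{proof}
Let $\beta_0$ be the class given by $v_x+v_y+v_z=0$. Then $\mu \cdot \beta_0 = 2$ and $-K_X \cdot \beta_0 = 1$. By Lemma~\ref{lem:cell}, every cell is big and omits exactly one of $x,y,z$. If it omits $x$, then it has exactly one ray of color $a$ by Lemma~\ref{lem:positive}~(i), and similarly for $y$ and $z$.

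Consider the lattice $N_B := \ZZ^{n+1}/\langle v_x,v_y,v_z \rangle$. The projection identifies $\lambda$ with $(N_B)_\QQ$. For each cell $J$, the set $J' := J \setminus \{x,y,z\}$ gives a basis of $N_B$. The first two coordinates define a surjection $N_B \to (\ZZ/2\ZZ)^2$, which sends the three colors to the three nonzero elements and the other rays to zero. So $J'$ contains at least two colors.

Suppose that $J$ omits $x$. For a point of $\cone(J')$, let $s_a,s_b,s_c$ be the sums of its coordinates of the three colors. The intersection of $J$ with $\lambda$ is identified with the part of $\cone(J')$ where $s_a \ge s_b$ and $s_a \ge s_c$. If $J'$ contains the color $b$, then $s_a = s_b$ is a facet of this part, cut out by $J \setminus \{y\}$. The cell on the other side contains $J \setminus \{y\}$ and omits only one of $x,y,z$. So it is $J' \cup \{x,z\}$. This proves the assertions on colors, and it shows that $\cone(J')$ is covered by the cells containing $J'$.

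It follows that the coordinates of a point of $\cone(J')$ are coefficients of its unique expression on a cone of $\Sigma$. They are therefore independent of $J'$, which means that the cones $\cone(J')$ meet in common faces. They form a complete regular fan. Let $B$ be its toric variety. The sets $J'$, each joined with any two of $x,y,z$, are the maximal cones of a toric $\PP_2$-bundle over $B$.

Let $X'$ be the hypersurface $ax^2+by^2+cz^2=0$ in this bundle, and take a point of $X'$ over the affine chart of $J'$. If only one fiber coordinate is nonzero, say $x$, then $a$ vanishes at the point and so $J'$ contains the color $a$. If two are nonzero, then $J'$ contains the color belonging to one of them. In both cases, the point lies in the chart of a cell of $\Sigma$. Thus $X'$ is a complete open subset of $X$, and we conclude $X' = X$.
\end{proof}

\section{Diagonal conic fibrations}
\label{sec:conic}

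It remains to prove Assertions~(ii) and~(iii) of Theorem~\ref{thm:mirror}. We begin with a condition under which the exceptional manifolds still have a mirror.

\begin{lemma}
\label{lem:half}
In the situation of Proposition~\ref{prop:bundle}, let $h$ be a squarefree monomial in the Cox coordinates of $B$ which is coprime to $c$ and satisfies $2\deg(h) = \deg(ab)$. Then $X$ has a toric mirror.
\end{lemma}

\begin{proof}
The monomials $T^{S_1} := hxy$ and $T^k := cz^2$ define a binomial system. Apply Proposition~\ref{prop:mirror}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}~(ii)]
By the proof of Assertion~(i), we may assume that we are in the situation of Proposition~\ref{prop:bundle}. Then $\dim(B)$ is two or three. Let $\Gamma \subseteq B$ be an invariant curve. Put $\delta := -K_B \cdot \Gamma$ and let $\gamma_a,\gamma_b,\gamma_c$ be the degrees on $\Gamma$ of the divisors of $a,b,c$.

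The cone of $\Gamma$ contains a colored ray, say of color $a$. Lift the class of $\Gamma$ to $\beta \in \ker(P)$ with $\beta_x = 0$. Then
$$
\mu \cdot \beta \ = \ \gamma_a,
\qquad
2\beta_y \ = \ \gamma_a - \gamma_b,
\qquad
2\beta_z \ = \ \gamma_a-\gamma_c .
$$
In particular, $\gamma_a,\gamma_b,\gamma_c$ have the same parity. By Proposition~\ref{prop:bundle}, the class $\beta$ is nonnegative outside a cone of $\Sigma$. So Lemma~\ref{lem:positive}~(iii) gives
\begin{equation}
\label{eq:delta}
-K_X \cdot \beta \ = \ \delta - \frac{\gamma_b+\gamma_c}{2} \ \ge \ 1.
\end{equation}

We show $\delta \ge 2$. If $a$ is the only color in the cone of $\Gamma$, then both rays completing it to a maximal cone have color $b$ or $c$. So $\gamma_b+\gamma_c = 2$, and~\eqref{eq:delta} gives the claim. Otherwise the cone consists of two rays, say of colors $a$ and $b$. Then $\gamma_c \ge 0$, and $\delta = 2+\gamma_a+\gamma_b$ is even. Adding~\eqref{eq:delta} to its analogue for $b$ yields $3\delta/2 \ge 1 + \gamma_c$, and the claim follows again.

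By the classification of toric Fano manifolds of dimension at most three~\cite{Ba}, the variety $B$ is one of
$$
\PP_1^2, \qquad \PP_1^3, \qquad \PP_2, \qquad \PP_3, \qquad \PP_1 \times \PP_2, \qquad \mathrm{Bl}_{\rm pt}\PP_3 .
$$
In the first two cases, each color that occurs consists of one pair of opposite rays. After renaming, we have $a = a_1a_2$ and $b = b_1b_2$, and we take $h := a_1b_1$. In the other cases, there are three or four linearly equivalent invariant prime divisors, each meeting all other invariant prime divisors, and every maximal cone has at most one further ray. Since each maximal cone contains two colors, at least two of these divisors are colored. After renaming, $a$ and $b$ are then single variables of equal degree, and we take $h := a$. In all cases, Lemma~\ref{lem:half} applies.
\end{proof}

Conversely, a toric degeneration can force a class like $\deg(h)$ to be effective. We use the theorem of de Fernex and Hacon~\cite{dFH} that, for any line bundle on a smooth family of Fano manifolds, $h^0$ is constant along the fibers. In particular, the hypotheses of the following statement are deformation invariant.

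\begin{proposition}
\label{prop:obstr}
Let $X$ be a Fano manifold and let $\mu,\xi_1,\xi_2,\xi_3 \in \Pic(X)$. Assume that $h^0(X,\mu) \le 2$, that all $\xi_i$ and $\mu - 2\xi_i$ are effective, and that no $\mu - \xi_i - \xi_j$ with $i \ne j$ is effective. Then $X$ has no toric degeneration.
\end{proposition}

For the proof, let $\mathcal{X} \to C$ be a toric degeneration of $X$ and let $M$ be the character lattice of $X_0$. After a finite base change and shrinking, $C$ is affine, $X_0$ is a principal divisor, and there is a group $K$ of Weil divisors on $\mathcal{X}$ without vertical components which restricts isomorphically onto the Picard group of each fiber other than $X_0$. Every $D \in K$ restricts to a Weil divisor $D_0$ on $X_0$. Choose a homomorphism $D \mapsto g_D$ from $K$ to $\CC(X_0)^*$ such that $D_0 + \div(g_D)$ is torus invariant, and set
$$
V(D) \ := \ \{ g_D^{-1}\, s\vert_{X_0}; \ s \in H^0(\mathcal{X},D) \} \ \subseteq \ \CC[M].
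$$
Then $V(D)V(D') \subseteq V(D+D')$. Moreover, $V(D)$ is the special fiber of the locally free module $H^0(\mathcal{X},D)$ over $C$, so its dimension is $h^0(X,D)$.

\begin{lemma}
\label{lem:saturated}
For every $D \in K$, there is a polyhedron $\Pi_D \subseteq M_\QQ$ such that, for all $k \ge 1$, the space $V(kD)$ is spanned by the $\chi^u$ with $u \in k\Pi_D \cap M$.
\end{lemma}

\begin{proof}
We use inversion of adjunction and the normality of the reduced boundary of a plt pair~\cite[Thm.~5.50, Prop.~5.51]{KM}. We also use that a $\QQ$-Cartier Weil divisor on a klt variety defines a Cohen--Macaulay sheaf~\cite[Cor.~5.25]{KM}, whose restriction to a normal Cartier divisor is therefore reflexive.

As $X_0$ is klt, the pair $(\mathcal{X},X_0)$ is plt. Consider the relative anticanonical cone
$$
\mathcal{Y} \ := \ \Spec \bigoplus_{m \ge 0} H^0(\mathcal{X},-mK_{\mathcal{X}}).
$$
By Kawamata--Viehweg vanishing, its special fiber $Y_0$ is the anticanonical cone over $X_0$. This is a Gorenstein toric variety and so has canonical singularities. The canonical class of $\mathcal{Y}$ is Cartier, and $(\mathcal{Y},Y_0)$ is plt.

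Pull $D$ back to $\mathcal{Y}$. Since $\mathcal{Y}$ is klt, the algebra $\bigoplus_{k \ge 0} \mathcal{O}_{\mathcal{Y}}(kD)$ is finitely generated~\cite{BCHM}. It defines a small $\CC^*$-equivariant modification $\mathcal{Y}' \to \mathcal{Y}$ on which the transform $D'$ of $D$ is $\QQ$-Cartier and relatively ample. The special fiber $Y_0'$ is the strict transform of $Y_0$, and $(\mathcal{Y}',Y_0')$ is plt. So $Y_0'$ is normal, $Y_0' \to Y_0$ is crepant and birational, and $D'$ restricts to a Weil divisor $D_0'$. Vanishing shows that
$$
\bigoplus_{m \in \ZZ} H^0(\mathcal{X},kD-mK_{\mathcal{X}})
\ = \ H^0(\mathcal{Y}',kD')
\ \longrightarrow \ H^0(Y_0',kD_0')
$$
is surjective. Taking $\CC^*$-invariants, we find
$$
V(kD) \ = \ \{ g \in \CC(X_0); \ g = 0 \text{ or } \div(g) + k(D_0' + \div(g_D)) \ge 0 \text{ on } Y_0' \}.
$$
The divisor $D_0' + \div(g_D)$ is supported on transforms of toric divisors of $Y_0$ and on exceptional divisors. The latter have discrepancy zero. Hence they appear on every resolution of $Y_0$, in particular on a toric one, and so define toric valuations. Thus $V(kD)$ is cut out of $\CC[M]$ by lower bounds for finitely many toric valuations, and the bounds are proportional to $k$. The assertion follows.
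\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obstr}]
Suppose that there is a toric degeneration, and identify $\Pic(X)$ with $K$. By Lemma~\ref{lem:saturated}, there are monomials $\chi^{p_i} \in V(\mu-2\xi_i)$ and $\chi^{q_i} \in V(\xi_i)$. The three monomials $\chi^{p_i+2q_i}$ lie in $V(\mu)$, which has dimension at most two. So $p_i+2q_i = p_j+2q_j$ for some $i \ne j$, and thus $p_i+p_j \in 2M$.

For $D := \mu-\xi_i-\xi_j$, we have $\chi^{p_i+p_j} \in V(2D)$. By Lemma~\ref{lem:saturated}, the lattice point $(p_i+p_j)/2$ lies in $\Pi_D$. Hence $V(D) \ne 0$ and $D$ is effective on $X$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}~(iii)]
Let $H_1,H_2,H_3,\xi,\eta$ be a basis of $\ZZ^5$. Take variables $e_{ij}$, $a_i$, $x_i$, where $1 \le i,j \le 3$, with degrees
$$
\deg(e_{ij}) \ = \ H_i,
\qquad
\deg(a_i) \ = \ \xi-2H_i,
\qquad
\deg(x_i) \ = \ \eta+H_i .
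$$
These are the Cox coordinates of a toric tenfold $Z$, which is a $\PP_2$-bundle over a $\PP_2$-bundle over $\PP_2 \times \PP_2 \times \PP_2$. Let $X \subseteq Z$ be the hypersurface
$$
a_1x_1^2+a_2x_2^2+a_3x_3^2 \ = \ 0
$$
of degree $\mu = \xi+2\eta$. It is smooth, as the $x_i$ have no common zero on $Z$. An eight-dimensional subtorus of the torus of $Z$ acts effectively on it. With $H := H_1+H_2+H_3$, adjunction gives
$$
-K_X \ = \ H + 2\xi + (\eta+H).
$$
The three summands are base point free on $Z$ and relatively ample for the three respective stages of the tower. So $X$ is a Fano manifold of dimension nine.

The hypersurface ring is factorial, because $x_1$ is prime in it and inverting $x_1$ yields a localized polynomial ring. The unstable locus has codimension two in its spectrum. Hence it is the Cox ring of $X$.

We apply Proposition~\ref{prop:obstr} with $\xi_i := \deg(x_i)$, so that $\mu-2\xi_i = \deg(a_i)$. The class $2H_k-H_i-H_j$ is the degree of a monomial in the $e$-variables only for $i=j=k$. Therefore, the $a_ix_i^2$ are the only monomials of degree $\mu$, and $h^0(X,\mu)=2$. For the same reason, there is no monomial of degree
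$$
\mu-\xi_i-\xi_j \ = \ \xi-H_i-H_j, \qquad i \ne j.
$$
So neither $X$ nor any Fano deformation of it has a toric degeneration. For $n>9$, the pullbacks of these classes give the same conclusion for $X \times \PP_{n-9}$.
\end{proof}

\end{document}
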